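\documentclass[12pt]{article}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}

\def\proof{\smallskip\noindent {\it Proof: \ }}
\def\endproof{\hfill$\square$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\field}{{\bf k}}
\newcommand{\lk}{\mbox{\upshape lk}\,}
\newcommand{\cro}{\mbox{\upshape cr}}

\title{Genus bounds for flag and balanced complexes in manifolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Euler's inequality for triangle-free graphs on surfaces is extended to all
dimensions. If the graph of a $k$-dimensional simplicial complex has no clique
of size $k+2$, and the complex embeds in a closed $2k$-manifold $M$, then
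$f_k\leq 2f_{k-1}+2^k\beta_k(M;\F_2)$. Both constants are best possible. When
$M$ is a sphere this proves the conjecture of Kalai, Nevo and Novik on balanced
complexes, as well as the corresponding inequality for flag complexes. The same
method extends Ringel's formula for the genus of complete bipartite graphs. For
even $m_0,\ldots,m_k\geq 4$, the least middle Betti number of a closed
$2k$-manifold containing the join $[m_0]*\cdots*[m_k]$ is exactly
$2^{-k}\prod_i (m_i-2)$.
\end{abstract}

\section{Introduction}

The subject of this paper is the number of faces that a $k$-dimensional
simplicial complex can have if it embeds in a given $2k$-dimensional manifold.
We write $f_i$ for the number of $i$-dimensional faces and $\beta_i$ for the
$i$th Betti number with coefficients in $\F_2$. We first recall what is known
and then describe our results, leaving the definitions for later sections.

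For $k=1$, Euler's formula gives two inequalities. A graph with at least three
vertices on a closed connected surface $M$ satisfies
$f_1\leq 3f_0-6+3\beta_1(M)$, and if it has no triangles, then
$f_1\leq 2f_0-4+2\beta_1(M)$. The first yields Heawood's lower bound on the
genus of complete graphs. The second yields a lower bound on the genus of
complete bipartite graphs, which Ringel \cite{Ri} showed to be exact.

Much work has been devoted to the first inequality in higher dimensions.
K\"uhnel \cite{Kuh95} conjectured an analog of Heawood's inequality for
triangulated $2k$-manifolds, and Novik and Swartz \cite{NS} deduced it from
their theorem on socles of Buchsbaum modules. K\"uhnel's version for embedded
skeleta of a simplex is studied in \cite{GMPPTW, PT, DS}. For piecewise linear
embeddings, Adiprasito \cite{Ad} obtained it from his Lefschetz theorem,
together with the Gr\"unbaum--Kalai--Sarkaria inequality
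$f_k\leq (k+2)f_{k-1}$ for complexes in $S^{2k}$. It is much less clear when
such bounds are attained. Novik and Swartz point out how few triangulations are
known to achieve equality in K\"uhnel's inequality for $k\geq 2$; see also the
survey \cite{Kuh23}.

The second inequality has two natural generalizations. Bipartite graphs
correspond to balanced complexes. Kalai, Nevo and Novik \cite{KNN} conjectured
that a balanced $k$-dimensional complex in $S^{2k}$ satisfies
$f_k\leq 2f_{k-1}$, and they proposed a stronger algebraic statement in terms
of balanced shifting. Triangle-free graphs correspond to flag complexes, and
for these the same inequality is predicted by the Singer conjecture on
$\ell^2$-homology; see Davis and Okun \cite{DO}. To our knowledge, the best
constant in the literature for either class is the general constant $k+2$.

Here we prove both inequalities, in a common form that is valid for topological
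embeddings in every closed manifold. If the graph of a $k$-dimensional complex
$\Delta$ has no clique of size $k+2$ and $\Delta$ embeds in a closed
$2k$-manifold $M$, then
$$
f_k(\Delta)\leq 2f_{k-1}(\Delta)+2^k\beta_k(M);
$$
see Theorem \ref{clique-free}. The algebraic conjecture of \cite{KNN} follows
from Theorem \ref{balanced}.

Our bound for balanced complexes is attained in every dimension. Let
$[m_0]*\cdots*[m_k]$ be the join of $k+1$ discrete sets of sizes
$m_0,\ldots,m_k$. We show that for even $m_i\geq4$ the minimum of $\beta_k(M)$
over all closed $2k$-manifolds containing this complex equals
$$
\frac{(m_0-2)(m_1-2)\cdots(m_k-2)}{2^k};
$$
see Theorem \ref{ringel}. For $k=1$ this is Ringel's formula with even
parameters. When all $m_i$ equal $m$, Dzhenzher and Skopenkov \cite{DS} had
obtained a lower bound of order $m^2$. For arbitrary parameters we determine
the minimum only asymptotically.

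All of these results come from one statement, Theorem \ref{main}. It embeds a
certain space of vector-valued cycles of $\Delta$ as an isotropic subspace of
$H_k(M)\otimes V$, where $V$ is an auxiliary bilinear space. Two ideas in its
proof are borrowed. One is to count crossings on the moment curve, as in the
theory of the van Kampen obstruction \cite{vK}. The other is to prove
nonvanishing in characteristic two by differentiating with respect to generic
parameters, which is due to Papadakis and Petrotou \cite{PP}. For balanced
complexes our cycles are the stresses of \cite{KNN}. For other complexes we
construct the coefficients from the missing edges.

The paper is organized as follows. Section 2 introduces the cycles, states
Theorem \ref{main}, and contains the algebraic part of its proof. The
topological part is in Section 3. Section 4 treats complexes without large
cliques, and Section 5 treats balanced complexes. In Section 6 we compute the
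genus of complete multipartite complexes. Section 7 discusses sharpness and
lists open problems.

\section{Frames and their cycles}

In this section we state the theorem on which the rest of the paper rests, and
prove the algebraic identities needed for it.

Throughout, $k\geq 1$ and $\Delta$ is a finite simplicial complex of dimension
$k$. The {\em link} of a face $F$ is
$\lk F=\{\sigma : \sigma\cap F=\emptyset,\ \sigma\cup F\in\Delta\}$.
Manifolds are topological, and an embedding is a continuous injection of the
geometric realization. Unless stated otherwise, all fields have
{\bf characteristic two}, so no signs or orientations are needed. Simplicial
chain complexes are augmented. Thus the coefficients of a $0$-cycle sum to
zero, and every multiple of the empty face is a $(-1)$-cycle.

A {\em bilinear space} is a finite-dimensional vector space with a
nondegenerate symmetric bilinear form, which we always denote by $b$. Tensor
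products carry the product form, and the empty tensor product is the ground
field with $b(x,y)=xy$. A subspace is {\em isotropic} if $b$ vanishes on it
identically. Such a subspace has at most half the dimension of the whole space.
A bilinear space is {\em anisotropic} if $b(x,x)\neq 0$ for all $x\neq 0$.

A {\em frame} for $\Delta$ over a field $\field$ consists of the following
data.
\begin{enumerate}
\item A finite family of bilinear spaces $(V_x)_{x\in X}$ over $\field$.
\item For each vertex $v$, a subset $X_v\subseteq X$, such that
$X_u\cap X_v=\emptyset$ whenever $\{u,v\}$ is an edge of $\Delta$.
\item For each vertex $v$, vectors $p_{v,i},q_{v,i}$ ($1\leq i\leq N_v$) in
$U_v:=\bigotimes_{x\in X_v}V_x$ with
$$
b(p_{v,i},p_{v,j})=b(q_{v,i},q_{v,j})=0,\qquad
b(p_{v,i},q_{v,j})=\delta_{ij}\qquad\mbox{for all } i,j.
$$
\end{enumerate}
Given a frame, adjoin independent indeterminates $t_{v,i}$ to $\field$, call
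the resulting field $\K$, and extend all scalars to $\K$. Set
$$
\ell_{v,i}=p_{v,i}+t_{v,i}\,q_{v,i},\qquad
L_v=\mbox{\upshape Span}\,\{\ell_{v,1},\ldots,\ell_{v,N_v}\}\subseteq U_v.
$$
The vectors $\ell_{v,i}$ are linearly independent. Since
$b(\ell_{v,i},\ell_{v,j})=2t_{v,i}\delta_{ij}=0$, the subspace $L_v$ is
isotropic.

For a face $F$, let $R_F$ be the tensor product of those $V_x$ for which
$x\notin\bigcup_{v\in F}X_v$. We write $V=R_\emptyset$. By condition (2), for
every $\sigma\in\lk F$ we have
$R_F=\left(\bigotimes_{v\in\sigma}U_v\right)\otimes R_{F\cup\sigma}$. Define
$$
W_F(\sigma)=\Big(\bigotimes_{v\in\sigma}L_v\Big)\otimes R_{F\cup\sigma}
\subseteq R_F .
$$
Note that $W_F(\sigma)\subseteq W_F(\rho)$ whenever $\rho\subseteq\sigma$.

Let $Z_F$ be the space of all $(k-|F|)$-dimensional cycles
$z=\sum_\sigma z_\sigma\,\sigma$ of $\lk F$, with coefficients in $R_F$, such
that $z_\sigma\in W_F(\sigma)$ for every $\sigma$. If $F$ is a $k$-face, then
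$Z_F=R_F$. We write $Z=Z_\emptyset$. Finally, we call the frame
{\em anisotropic} if $R_F$ is anisotropic over $\K$ for every $k$-face $F$.

If $\Delta$ is embedded in a closed $2k$-manifold $M$, then each $k$-cycle $z$
with coefficients in $V$ has a homology class
$[z]\in H_k(M;\F_2)\otimes V$. The tensor product of the intersection form of
$M$ with $b$ makes this into a bilinear space, by Poincar\'e duality. We denote
its form by $\langle\ ,\ \rangle$.

\begin{theorem}\label{main}
Let $\Delta$ be a $k$-dimensional complex with an anisotropic frame, embedded
in a closed $2k$-manifold $M$. Then the map $z\mapsto[z]$ from $Z$ to
$H_k(M;\F_2)\otimes V$ is injective, and its image is isotropic. In particular,
$$
\dim_\K Z\leq \frac{1}{2}\,\beta_k(M)\dim_\K V .
$$
\end{theorem}

The idea is to recover the coefficients of $z$ from $[z]$ by differentiating,
once for each vertex of a $k$-face. Each derivative takes us to a link.

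Let $z\in Z_F$ and let $v$ be a vertex of $\lk F$. For $\sigma\ni v$ there is a
unique expression
$$
z_\sigma=\sum_{i}\ell_{v,i}\otimes z^i_\sigma,\qquad
z^i_\sigma\in W_{F\cup v}(\sigma\setminus v).
$$
Put $z^{v,i}=\sum_{\sigma\ni v}z^i_\sigma\,(\sigma\setminus v)$. In the
boundary of $z$, the coefficient of every face containing $v$ is zero. Hence
$z^{v,i}$ is a cycle, and $z^{v,i}\in Z_{F\cup v}$.

Let $D_{v,i}=\partial/\partial t_{v,i}$. This derivation acts on each $R_F$
through the coordinates in a basis defined over $\field$. It satisfies the
Leibniz rule with respect to $b$ and to tensor products. It takes cycles to
cycles, although it need not preserve $Z_F$.

\begin{lemma}\label{pairing}
Let $z\in Z_F$, let $v$ be a vertex of $\lk F$, and let $D=D_{v,i}$. Let
$\sigma$ and $\tau$ be $(k-|F|)$-faces of $\lk F$.
\begin{enumerate}
\item If $\sigma\cap\tau$ contains a vertex other than $v$, then
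$b(Dz_\sigma,z_\tau)=0$.
\item If $v\in\sigma\cap\tau$, then
$b(Dz_\sigma,z_\tau)=b(z^i_\sigma,z^i_\tau)$.
\end{enumerate}
\end{lemma}

\proof Suppose $u\in\sigma\cap\tau$ and $u\neq v$. The vectors $\ell_{u,j}$ are
killed by $D$, so $D$ preserves $L_u\otimes R_{F\cup u}$. This subspace is
isotropic and contains $z_\sigma$ and $z_\tau$, which proves (1). For (2), note
that
$$
Dz_\sigma=q_{v,i}\otimes z_\sigma^i+\sum_j\ell_{v,j}\otimes Dz^j_\sigma .
$$
The second term is orthogonal to $z_\tau$ because $L_v$ is isotropic, and
$b(q_{v,i},\ell_{v,j})=\delta_{ij}$.
\endproof

We now label the vertices of $\Delta$ by distinct integers, which orders them
linearly. For two $r$-faces $\sigma=\{v_0<\cdots<v_r\}$ and
$\tau=\{w_0<\cdots<w_r\}$, write $\sigma\prec\tau$ if
$$
v_0<w_0<v_1<w_1<\cdots<v_r<w_r .
$$
For $r=-1$ we agree that $\emptyset\prec\emptyset$. For $z\in Z_F$ define
$$
\nu(z)=\sum_{\sigma\prec\tau}b(z_\sigma,z_\tau)\in\K .
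$$
In particular, $\nu(z)=b(z,z)$ when $F$ is a $k$-face.

The quantity $\nu$ counts crossings on the moment curve
$\mu(s)=(s,s^2,\ldots,s^{2r})$ in $\R^{2r}$. Let $r\geq1$ and
$0<\varepsilon<1$. Let $g$ and $g^+$ be the maps to $\R^{2r}$ that are affine
on faces and satisfy $g(v)=\mu(v)$ and $g^+(v)=\mu(v+\varepsilon)$. Any $2r+1$
points of the moment curve are affinely independent. Moreover, two
$r$-simplices with disjoint vertex sets on the curve meet if and only if their
vertices alternate, and in that case they cross transversally at one interior
point. Thus $g(\sigma)$ meets $g^+(\tau)$ if and only if
\begin{equation}\label{alternate}
\begin{array}{ll}
v_0\leq w_0<v_1\leq w_1<\cdots<v_r\leq w_r, &\mbox{or}\\
w_0<v_0\leq w_1<v_1\leq\cdots\leq w_r<v_r .
\end{array}
\end{equation}
For every $r\geq 0$, set $\cro(\sigma,\tau)=1$ if (\ref{alternate}) holds, and
$\cro(\sigma,\tau)=0$ otherwise. We will use three properties of these numbers.
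\begin{enumerate}
\item[(a)] If $\sigma\cap\tau=\emptyset$, then $\cro(\sigma,\tau)=1$ if and only
if $\sigma\prec\tau$ or $\tau\prec\sigma$.
\item[(b)] If $\sigma\cap\tau=\{v\}$ and $v$ is the least vertex of
$\sigma\cup\tau$, then $\cro(\sigma,\tau)=1$ if and only if
$\sigma\setminus v\prec\tau\setminus v$.
\item[(c)] If $y$ and $y'$ are $r$-cycles with coefficients in a bilinear
space, then
$$\sum_{\sigma,\tau}\cro(\sigma,\tau)\,b(y_\sigma,y'_\tau)=0.$$
\end{enumerate}
The first two are read off from (\ref{alternate}). For $r\geq1$, property (c)
says that two $r$-cycles in $\R^{2r}$ have intersection number zero. For $r=0$
it holds because $\cro$ is identically $1$ and the coefficients of $y$ sum to
zero.

\begin{lemma}\label{derivative}
Let $z\in Z_F$ with $|F|\leq k$, and let $v$ be the least vertex of $\lk F$.
Then $D_{v,i}\,\nu(z)=\nu(z^{v,i})$.
\end{lemma}

\proof Write $D=D_{v,i}$. By the Leibniz rule, the symmetry of $b$, and (a),
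$$
D\nu(z)=\sum_{\sigma\cap\tau=\emptyset}\cro(\sigma,\tau)\,b(Dz_\sigma,z_\tau).
$$
By (c), applied to the cycles $Dz$ and $z$, this equals the same sum taken over
the pairs with $\sigma\cap\tau\neq\emptyset$. Lemma \ref{pairing} then gives
$$
D\nu(z)=\sum_{\sigma\cap\tau=\{v\}}\cro(\sigma,\tau)\,b(z^i_\sigma,z^i_\tau),
$$
and by (b) the right-hand side is $\nu(z^{v,i})$.
\endproof

\section{The intersection form}

This section supplies the first derivative, which is the only one that involves
the manifold, and completes the proof of Theorem \ref{main}. We regard $\Delta$
as a subspace of $M$.

Let $\delta\subset M\times M$ be the diagonal, and let
$\omega\in H^{2k}(M\times M,\,M\times M\setminus\delta;\F_2)$ be its Thom
class. The intersection number of two $k$-cycles is the value of $\omega$ on
their cross product. So for $k$-cycles $y,y'$ of $\Delta$ with coefficients in
$V$,
\begin{equation}\label{thom}
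\langle[y],[y']\rangle=
\omega\Big(\sum_{\sigma,\tau}b(y_\sigma,y'_\tau)\,\sigma\times\tau\Big).
\end{equation}
The {\em deleted product} $\widetilde\Delta$ is the subcomplex of
$\Delta\times\Delta$ formed by the cells $\sigma\times\tau$ with
$\sigma\cap\tau=\emptyset$. It misses $\delta$, so $\omega$ restricts to a
class on the pair $(\Delta\times\Delta,\widetilde\Delta)$. Hence the cells of
$\widetilde\Delta$ may be dropped from the chain in (\ref{thom}).

We also need a standard fact about odd maps. Let $Y$ be a finite cell complex
with an involution that permutes the cells freely, and let $\xi$ be an
invariant cellular $n$-cycle with coefficients in $\K$, where $n\geq1$.
\begin{quote}
$(*)$ \ The element $\gamma_*[\xi]\in H_n(S^n;\K)=\K$ is the same for all
equivariant maps $\gamma:Y\to S^n$, where $S^n$ has the antipodal action.
\end{quote}
Indeed, $\xi$ is the transfer of a cycle $\bar\xi$ of the quotient of $Y$. The
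transfer is natural and maps $H_n(\R P^n;\K)$ isomorphically onto
$H_n(S^n;\K)$. Therefore $\gamma_*[\xi]=w^n(\bar\xi)$, where $w$ is the first
Stiefel--Whitney class of the double cover defined by $Y$.

\begin{lemma}\label{first-derivative}
Let $z\in Z$ and let $v$ be the least vertex of $\Delta$. Then
$$\langle[D_{v,i}z],[z]\rangle=\nu(z^{v,i}).$$
\end{lemma}

\proof By (\ref{thom}) and Lemma \ref{pairing}, the left-hand side equals
$\omega(c)$, where
$$
c=\sum_{\sigma\cap\tau=\{v\}}b(z^i_\sigma,z^i_\tau)\,\sigma\times\tau
$$
is a relative cycle of $(\Delta\times\Delta,\widetilde\Delta)$. Observe that
$c$ is invariant under exchanging the two factors.

Let $P$ be the union of the closed cells $\sigma\times\tau$ over all pairs of
$k$-faces with $\sigma\cap\tau=\{v\}$, and let $Y=P\cap\widetilde\Delta$. Then
$P$ is a cone with apex $(v,v)$ and base $Y$, and it meets the diagonal only at
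the apex. The exchange of factors permutes the cells of $Y$ freely, and
$\partial c$ is an invariant $(2k-1)$-cycle of $Y$.

Shrink the closed star of $v$ linearly toward $v$ until it lies in a chart of
$M$ homeomorphic to $\R^{2k}$. Let $h$ be the resulting embedding of the star
in $\R^{2k}$. During the shrinking $Y$ stays off the diagonal, so $\omega(c)$
does not change. Over the chart, $\omega$ is the pullback of the generator of
$H^{2k}(\R^{2k},\R^{2k}\setminus0;\F_2)$ under the difference map. It follows
that
$$
\omega(c)=(\gamma_h)_*[\partial c],\qquad\mbox{where }\quad
\gamma_h(x,y)=\frac{h(x)-h(y)}{|h(x)-h(y)|}\in S^{2k-1}.
$$

Now let $g,g^+$ be the moment curve maps of Section 2, with $r=k$. If
$\sigma\cap\tau=\{v\}$, then $\sigma\cup\tau$ has $2k+1$ vertices, so $g$ is
injective on $\sigma\cup\tau$. Hence $\gamma_g$ is defined on $Y$, and by
$(*)$ we may replace $h$ with $g$. For small $\varepsilon$, the maps
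$g(x)-g(y)$ and $g(x)-g^+(y)$ are homotopic as maps
$(P,Y)\to(\R^{2k},\R^{2k}\setminus 0)$. On a cell $\sigma\times\tau$, the
second map has exactly $\cro(\sigma,\tau)$ zeros, and any such zero is interior
and transversal. Therefore
$$
\omega(c)=\sum_{\sigma\cap\tau=\{v\}}\cro(\sigma,\tau)\,b(z^i_\sigma,z^i_\tau),
$$
which is $\nu(z^{v,i})$ by (b).
\endproof

\noindent{\it Proof of Theorem \ref{main}: \ }
Let $z,z'\in Z$. If two $k$-faces $\sigma,\tau$ share a vertex $v$, then
$z_\sigma$ and $z'_\tau$ both lie in the isotropic subspace
$L_v\otimes R_{\{v\}}$. Thus the chain in (\ref{thom}) is supported on
$\widetilde\Delta$, and $\langle[z],[z']\rangle=0$. So the image of $Z$ is
isotropic.

Now let $z\neq 0$, and choose a $k$-face $F=\{v_0,\ldots,v_k\}$ with
$z_F\neq0$. Expand
$$
z_F=\sum_{i_0,\ldots,i_k}\ell_{v_0,i_0}\otimes\cdots\otimes\ell_{v_k,i_k}
\otimes x_{i_0,\ldots,i_k},
$$
and fix indices for which $x=x_{i_0,\ldots,i_k}\in R_F$ is nonzero. Order the
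vertices of $\Delta$ so that $v_0<v_1<\cdots<v_k$ come first. Then $v_j$ is the
least vertex of $\lk\{v_0,\ldots,v_{j-1}\}$ for each $j$. One application of
Lemma \ref{first-derivative} and $k$ applications of Lemma \ref{derivative}
give
$$
D_{v_k,i_k}\cdots D_{v_1,i_1}\,\big\langle[D_{v_0,i_0}z],[z]\big\rangle
=b(x,x).
$$
Since $R_F$ is anisotropic, $b(x,x)\neq0$. Hence $[z]\neq0$.
\endproof

\section{Upper bounds on complexes without large cliques}

In this section we construct an anisotropic frame from the missing edges of a
complex, and deduce our version of Euler's inequality.

Recall that a complex is {\em flag} if every clique of its graph is a face. A
$k$-dimensional complex is {\em balanced} if its vertices can be colored with
$k+1$ colors so that the two ends of every edge receive different colors. The
graph of a $k$-dimensional complex of either kind has no clique of size $k+2$.

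\begin{theorem}\label{clique-free}
Let $\Delta$ be a $k$-dimensional simplicial complex whose graph has no clique
of size $k+2$. If $\Delta$ embeds in a closed $2k$-manifold $M$, then
$$
f_k(\Delta)\leq 2f_{k-1}(\Delta)+2^k\beta_k(M).
$$
\end{theorem}

An anisotropic frame has to meet two competing requirements. Each $U_v$ should
contain an isotropic subspace of almost half its dimension, while the factors
left over by a $k$-face should contain no isotropic vector at all. The next
lemma shows that both can be met.

\begin{lemma}\label{frame}
Let $\Delta$ be a $k$-dimensional complex whose graph has no clique of size
$k+2$, and let $r\geq2$. Then $\Delta$ has an anisotropic frame with
$N_v=\left(\frac12-2^{-r}\right)\dim U_v$ for every vertex $v$.
\end{lemma}

\proof Let $E$ be the set of {\em missing edges}, that is, pairs of vertices
that do not form an edge. Let $\field$ be the field of rational functions over
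$\F_2$ in indeterminates $a_{e,j}$, where $e\in E$ and $1\leq j\leq r$. For
$\alpha\in\{0,1\}^r$ write $a_e^\alpha=\prod_j a_{e,j}^{\alpha_j}$. We identify
$\{0,1\}^r$ with $\F_2^r$.

Let $X$ be the disjoint union of $E$ and the vertex set. For $x\in X$, let
$V_x$ have an orthogonal basis $(y_{x,\alpha})_{\alpha\in\F_2^r}$ with
$$
b(y_{e,\alpha},y_{e,\alpha})=a_e^\alpha\quad(e\in E),\qquad
b(y_{v,\alpha},y_{v,\alpha})=\prod_{e\in E,\ e\ni v}a_e^\alpha
\quad(v\mbox{ a vertex}).
$$
Let $X_v$ consist of $v$ and all missing edges containing $v$. Then
$X_u\cap X_v=\emptyset$ whenever $\{u,v\}$ is an edge.

The space $U_v$ has an orthogonal basis indexed by the tuples
$(\alpha_x)_{x\in X_v}$. Up to a square, the value of $b$ on a basis vector is
$\prod_{e\ni v}a_e^{\alpha_v+\alpha_e}$, with the sums taken in $\F_2^r$. This
value is unchanged when the same element of $\F_2^r$ is added to every
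$\alpha_x$. So the basis splits into orbits of size $2^r$, and after rescaling,
$b$ restricts on the span of each orbit to a nonzero multiple of the standard
dot product.

In such a span, the vectors whose coordinates sum to zero form a subspace of
dimension $2^r-1$. On this subspace $b$ is alternating, and its radical is
spanned by $(1,\ldots,1)$. A complement to the radical therefore has a
symplectic basis consisting of $2^{r-1}-1$ pairs. Spans of different orbits are
orthogonal. Collecting the pairs from all orbits, we obtain vectors
$p_{v,i},q_{v,i}$ with $N_v$ as claimed.

It remains to show that $R_F$ is anisotropic for every $k$-face $F$. The
factors of $R_F$ are indexed by the vertices $u\notin F$ and the missing edges
$e$ disjoint from $F$. So $R_F$ has an orthogonal basis indexed by tuples
$((\alpha_u),(\alpha_e))$, and the value of $b$ on each basis vector is a
monomial in the $a_{e,j}$. We claim that the exponents of this monomial, taken
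modulo 2, determine the tuple.

Let $u\notin F$. Since $F\cup u$ is not a clique, there is a missing edge
$e=\{u,v\}$ with $v\in F$. Neither $V_e$ nor $V_v$ is a factor of $R_F$, so the
exponent vector of $(a_{e,1},\ldots,a_{e,r})$ is $\alpha_u$. This determines
every $\alpha_u$. For a missing edge $e=\{u,u'\}$ disjoint from $F$, the
exponent vector is $\alpha_e+\alpha_u+\alpha_{u'}$, which then determines
$\alpha_e$. The claim follows.

For $x\in R_F$ with coordinates $x_\lambda\in\K$ we thus have
$b(x,x)=\sum_\lambda x_\lambda^2\,m_\lambda$, where the $m_\lambda$ are
monomials whose exponents are distinct modulo 2. After clearing denominators,
each $x_\lambda^2$ is a polynomial over $\F_2$ in which all exponents are even.
Different terms of the sum then have no monomial in common. So $b(x,x)=0$ only
if $x=0$.
\endproof

\noindent{\it Proof of Theorem \ref{clique-free}: \ }
Take the frame of Lemma \ref{frame} and put $\theta=\frac12-2^{-r}$. Then
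$\dim W_\emptyset(\sigma)=\theta^{|\sigma|}\dim V$ for every face $\sigma$. The
space $Z$ is the kernel of the boundary map
$$
\bigoplus_{\dim\sigma=k}W_\emptyset(\sigma)\longrightarrow
\bigoplus_{\dim\rho=k-1}W_\emptyset(\rho).
$$
Hence $\dim Z\geq(\theta^{k+1}f_k-\theta^kf_{k-1})\dim V$, and Theorem
\ref{main} gives
$$
\theta^{k+1}f_k-\theta^kf_{k-1}\leq\tfrac12\,\beta_k(M).
$$
Letting $r\to\infty$ and multiplying by $2^{k+1}$ completes the proof.
\endproof

\begin{corollary}
A $k$-dimensional flag or balanced complex that embeds in $S^{2k}$ satisfies
$f_k\leq 2f_{k-1}$.
\end{corollary}

\section{Balanced complexes}

For balanced complexes there is a much smaller frame, and it gives more precise
information.

Let $\Delta$ be a balanced $k$-dimensional complex with colors $0,\ldots,k$.
Let $\K$ be the field of rational functions over $\F_2$ in indeterminates
$t_v$, one for each vertex. A {\em stress} on $\Delta$ is a $\K$-valued
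function $s$ on the $k$-faces such that, for every $(k-1)$-face $\rho$,
\begin{equation}\label{stress}
\sum_{v\in\lk\rho}s(\rho\cup v)=0\qquad\mbox{and}\qquad
\sum_{v\in\lk\rho}t_v\,s(\rho\cup v)=0 .
\end{equation}

\begin{theorem}\label{balanced}
If a balanced $k$-dimensional complex embeds in a closed $2k$-manifold $M$,
then its space of stresses has dimension at most $2^k\beta_k(M)$.
\end{theorem}

\proof Let $X$ be the set of colors. For each color $x$, let $V_x$ be the plane
over $\F_2$ with a basis $p_x,q_x$ satisfying $b(p_x,p_x)=b(q_x,q_x)=0$ and
$b(p_x,q_x)=1$. For a vertex $v$ of color $x$, set $X_v=\{x\}$, $N_v=1$,
$p_{v,1}=p_x$ and $q_{v,1}=q_x$.

A $k$-face $F$ uses every color, so $R_F=\K$ and the frame is anisotropic. The
coefficients of an element of $Z$ have the form
$s(\sigma)\bigotimes_{v\in\sigma}\ell_{v,1}$. All vertices of $\lk\rho$ have
the same color, so the cycle condition at $\rho$ is exactly (\ref{stress}).
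Thus $Z$ is the space of stresses. Since $\dim V=2^{k+1}$, Theorem \ref{main}
gives the result.
\endproof

Theorem \ref{balanced} can be restated in terms of the Stanley--Reisner ring
$\K[\Delta]$, graded by colors. For each color, take the two linear forms
$\sum x_v$ and $\sum t_vx_v$, summed over the vertices of that color. The space
of stresses is dual to the component of degree $(1,\ldots,1)$ of the quotient
of $\K[\Delta]$ by these $2k+2$ forms. The matrix of (\ref{stress}) has entries
in $\mathbb{Z}[t_v]$, so its rank in characteristic zero is at least its rank
in characteristic two. We obtain the following.

\begin{corollary}\label{shifting}
Let $\Delta$ be a balanced $k$-dimensional complex that embeds in $S^{2k}$.
Over a field of characteristic $0$ or $2$, the quotient of the Stanley--Reisner
ring of $\Delta$ by two generic linear forms of each color vanishes in degree
$(1,\ldots,1)$.
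\end{corollary}

In the language of balanced shifting \cite{BN}, consider an order in which the
first two vertices of each color precede all other vertices. Corollary
\ref{shifting} says that every $k$-face of the shifted complex contains one of
these initial vertices. Equivalently, the shifted complex does not contain the
join of $k+1$ copies of $[3]$. This is the algebraic conjecture of Kalai, Nevo
and Novik \cite{KNN}.

The theorem also constrains balanced triangulations of spheres. For a set $S$
of colors, let $\Delta_S$ be the subcomplex induced on the vertices with colors
in $S$. If $\Delta$ is a balanced sphere, then its flag $h$-number $h_S$ equals
the dimension of the space of $(|S|-1)$-cycles of $\Delta_S$; see
\cite[Section III.4]{St96}.

\begin{corollary}
Let $\Delta$ be a balanced triangulation of $S^{2k}$, and let $S$ be a set of
$k+1$ of its $2k+1$ colors. Then $h_S\leq\sum_{x\in S}h_{S\setminus x}$.
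\end{corollary}

\proof Let $s$ be a $k$-cycle of $\Delta_S$ over $\K$, and let $x\in S$. For a
$(k-1)$-face $\rho$ of $\Delta_{S\setminus x}$, set
$s_x(\rho)=\sum_v t_v\,s(\rho\cup v)$, where $v$ runs over the vertices of color
$x$ in $\lk\rho$. Since $s$ is a cycle, so is $s_x$. The kernel of the map
$s\mapsto(s_x)_{x\in S}$ is the space of stresses on $\Delta_S$, which is zero
by Theorem \ref{balanced}.
\endproof

\section{The genus of complete multipartite complexes}

We now show that Theorem \ref{balanced} is attained, and so extend Ringel's
formula to all dimensions.

Let $K(m_0,\ldots,m_k)=[m_0]*\cdots*[m_k]$ be the balanced complex with $m_i$
vertices of color $i$, in which every set of vertices of distinct colors is a
face. Let $\beta(m_0,\ldots,m_k)$ be the minimum of $\beta_k(M)$ over all closed
$2k$-manifolds $M$ in which this complex embeds.

\begin{theorem}\label{ringel}
For all $k\geq1$ and $m_0,\ldots,m_k\geq3$,
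$$
\frac{1}{2^k}\prod_{i=0}^k(m_i-2)\ \leq\ \beta(m_0,\ldots,m_k)\ \leq\
2\prod_{i=0}^k\left\lceil\frac{m_i-2}{2}\right\rceil .
$$
If all $m_i$ are even, then the two bounds coincide, and the minimum is
attained by a $(k-1)$-connected manifold.
\end{theorem}

For the upper bound we use Milnor's description of the Brieskorn--Pham
singularities \cite[Sections 4--6 and 9]{Mi}. Let $a_0,\ldots,a_k\geq2$, let
$\phi(z)=z_0^{a_0}+\cdots+z_k^{a_k}$, and let $S^{2k+1}$ be a sufficiently small
sphere centered at the origin of $\C^{k+1}$. We need the following facts.
\begin{itemize}
\item The set $\Sigma=\phi^{-1}(0)\cap S^{2k+1}$ is a nonempty closed
$(2k-1)$-manifold, and it is connected if $k\geq2$.
\item The map $\phi/|\phi|:S^{2k+1}\setminus\Sigma\to S^1$ is a fiber bundle.
The closure of each fiber is a compact $2k$-manifold with boundary $\Sigma$.
\item Each fiber is homotopy equivalent to a wedge of $\prod_i(a_i-1)$ spheres
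of dimension $k$.
\end{itemize}

\noindent{\it Proof of Theorem \ref{ringel}: \ }
For the complex $K(m_0,\ldots,m_k)$, the solution space of (\ref{stress}) is
the tensor product, over all colors $i$, of the spaces
$$
\Big\{\,y\in\K^{m_i}\ :\ \sum_v y_v=\sum_v t_vy_v=0\,\Big\}.
$$
So it has dimension $\prod_i(m_i-2)$, and the lower bound follows from Theorem
\ref{balanced}.

It suffices to prove the upper bound when all $m_i$ are even, since increasing
$m_i$ only enlarges the complex. Write $m_i=2a_i$ and define
$$
M=\{z\in S^{2k+1}\ :\ \phi(z)\in\R\}.
$$
This is the union of the closures of the fibers over $1$ and $-1$, which meet
along their common boundary $\Sigma$. Thus $M$ is a closed connected
$2k$-manifold.

The complement of $M$ in $S^{2k+1}$ fibers over two open arcs, so it is
homotopy equivalent to two disjoint copies of the fiber. By Alexander duality,
the reduced integral homology of $M$ vanishes below degree $k$, and
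$$
\beta_k(M)=2\prod_i(a_i-1)=\frac{1}{2^k}\prod_i(m_i-2).
$$
For $k\geq2$ the fibers are simply connected and $\Sigma$ is connected. So $M$
is simply connected, and hence $(k-1)$-connected.

Finally, consider the points $(r_0\zeta_0,\ldots,r_k\zeta_k)$ of $S^{2k+1}$
with $r_i\geq0$ and $\zeta_i^{m_i}=1$. They form the join of the $k+1$ sets of
roots of unity, which is a copy of $K(m_0,\ldots,m_k)$. Since
$\zeta_i^{a_i}=\pm1$, the polynomial $\phi$ is real at all of these points. So
this copy lies in $M$.
\endproof

For $k=1$, the surfaces in this proof have the same genus as Lawson's minimal
surfaces in $S^3$ \cite{La}, and they contain the same configuration of great
circles. Lawson's surfaces suggested the construction.

\section{Examples, concluding remarks, and open problems}

\subsection{How sharp is the inequality?}

Neither constant in Theorem \ref{clique-free} can be lowered. The complex
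$K(2,m,\ldots,m)$ is a subcomplex of the suspension of a join of $k$ circles,
so it embeds in $S^{2k}$. It has $f_k=2m^k$ and $f_{k-1}=m^k+2km^{k-1}$, so the
coefficient $2$ is optimal.

For even $m$, embed $K(m,\ldots,m)$ in the manifold $M$ of Section 6. Then
$f_k=m^{k+1}$, $f_{k-1}=(k+1)m^k$, and $2^k\beta_k(M)=(m-2)^{k+1}$. The two
sides of the inequality are of order $m^{k+1}$ and differ by $O(m^{k-1})$. So
the coefficient $2^k$ is optimal as well. All of these examples are both flag
and balanced.

The hypothesis on cliques cannot be dropped, as planar triangulations already
show. It enters the proof at a single point. If a vertex $u$ is adjacent to all
vertices of a $k$-face $F$, then $U_u$ is a tensor factor of $R_F$, and so
$R_F$ is not anisotropic.

\begin{question}
Let $k+2\leq c\leq 2k$. What is the best constant $C$ such that
$f_k\leq Cf_{k-1}$ for all $k$-dimensional complexes in $S^{2k}$ whose largest
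clique has size at most $c$?
\end{question}

\subsection{Exact genus formulas}

Theorem \ref{ringel} determines $\beta(m_0,\ldots,m_k)$ asymptotically when all
$m_i$ tend to infinity, and exactly when all of them are even. For $k=1$,
Ringel's theorems \cite{Ri} show that the lower bound, rounded up, is the true
value for all parameters. We do not know the answer in higher dimensions.

\begin{problem}
Determine $\beta(m_0,\ldots,m_k)$ for $k\geq2$ when some of the $m_i$ are odd.
\end{problem}

Our construction does not apply to complete skeleta. In particular, we have not
settled the question suggested by the equality case of K\"uhnel's inequality in
\cite{NS}, and we close with it.

\begin{question}
For a fixed $k\geq2$, are there infinitely many triangulated closed
$2k$-manifolds in which every $k+1$ vertices form a face?
\end{question}

\end{document}
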